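# Slowly decaying random potentials and long-time quantum diffusion on $\mathbb Z^d$, $d\ge2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge2$, the discrete Schrödinger operator with random potential $|x|^{-\alpha}\omega_x$ has absolutely continuous spectrum on the whole free band for every $0<\alpha<1/2$. Decay like a negative power of $\log|x|$ suffices. The spectrum in the band is purely absolutely continuous if $\omega_x$ has a density. For the Anderson model with small coupling $\lambda$ and no decay, the same argument gives quantum diffusion up to times $\exp(\lambda^{-c})$, and a lower bound of the same form on the localization length.

## 1. Introduction

Let $(H_0\psi)(x)=-\sum_{|y-x|=1}\psi(y)$ on $\ell^2(\mathbb Z^d)$. Let $(\omega_x)$ be i.i.d. real variables with
$$\mathbb E\omega_x=0,\qquad \mathbb E\omega_x^2=1,\qquad \mathbb Ee^{c|\omega_x|}<\infty\ \text{ for some }c>0.$$
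Bernoulli, uniform and Gaussian laws are included.

### Previous results

On the line, the potential $|x|^{-\alpha}\omega_x$ gives absolutely continuous (a.c.) spectrum in the band if $\alpha>1/2$, and pure point spectrum if $\alpha<1/2$ [8]. González and Sadel [6] proved that on strips, square-summable random potentials leave the spectrum purely a.c. up to discrete eigenvalues. In dimension $d\ge2$ the threshold $1/2$ is expected to disappear. To our knowledge, the best results are the following.

- **Decaying potentials.** Bourgain [2] proved a.c. spectrum for $\alpha>1/2$; see also [4]. For $d\ge5$, $\alpha>1/3$ and a renormalized potential, he constructed an extended state at the band edge, and he suggested that every $\alpha>0$ should be accessible [3]. Liu, Shi and Zhang [11] extended that construction to $\alpha>1/4$.
- **Weak stationary disorder.** Erdős, Salmhofer and Yau [5] proved quantum diffusion up to times $\lambda^{-2-\kappa}$ for $d\ge3$ and a small $\kappa>0$. Black, Drogin and Hernández [1] proved time-averaged diffusive bounds for Gaussian disorder in all $d\ge2$, with $\kappa<2/13$ in $d=2$. Their lower bound on the localization length is $\lambda^{-2-\kappa/2}$, improving [14]. Exponential lower bounds are known for two-dimensional band matrices [10].
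- **Spectral type without decay.** Two recent preprints of OpenAI treat the uniform law. They give purely a.c. spectrum at weak disorder in a small window near the band edge for $d\ge3$ [12], and pure point spectrum for $d=2$ [13].

### New results

From now on $d\ge2$ and $\beta=1000d$.

**Theorem 1.** Let $v:[0,\infty)\to(0,\infty)$. Suppose there are $\alpha<1/2$ and $K<\infty$ such that, for large $r$, $v$ is $C^1$ and
$$r^{-\alpha}\le v(r)\le(\log r)^{-\beta},\qquad |rv'(r)|\le Kv(r).$$
Let $H=H_0+v(|x|)\omega_x$. Almost surely, $[-2d,2d]$ is an essential support of the a.c. spectrum of $H$. If $\omega_0$ has a density, the spectrum in $(-2d,2d)$ is almost surely purely a.c.

This covers $\lambda|x|^{-\alpha}\omega_x$ for all $\lambda>0$ and $0<\alpha<1/2$. By [13], some decay is necessary when $d=2$.

Let $\varepsilon(p)=-2\sum_j\cos p_j$ and $g_z(x)=(H_0-z)^{-1}_{x0}$. Throughout, $I$ is a compact interval in $(-2d,2d)\setminus(\{0\}\cup(2d+4\mathbb Z))$. Put
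$$H_\lambda=H_0+\lambda\omega,\qquad R_\lambda=\exp(\lambda^{-1/\beta}).$$

**Theorem 2.** For small $\lambda$, with probability at least $1-\exp(-c\lambda^{-2/\beta})$,
$$|(H_\lambda-z)^{-1}_{xx}-g_z(0)|\le\lambda^{1/\beta}$$
for all $|x|\le R_\lambda$ and all $z$ with $\operatorname{Re}z\in I$ and $R_\lambda^{-1/2}\le\operatorname{Im}z\le\lambda^2$. On this event, every normalized eigenfunction with eigenvalue in $I$ satisfies $|\psi(x)|^2\le CR_\lambda^{-1/2}$ for $|x|\le R_\lambda$.

Let $dp$ be normalized Haar measure on the torus. The free density of states and the Boltzmann diffusion constant are
$$\nu(E)=\int\delta(\varepsilon-E)\,dp,\qquad D(E)=\frac1{2\pi\nu(E)^2}\int(\partial_1\varepsilon)^2\,\delta(\varepsilon-E)\,dp .$$

**Theorem 3.** Let $\lambda\to0$, with $\lambda^2T\to\infty$ and $T\le R_\lambda^{1/3}$. For every $\mathbf k\in\mathbb R^d$,
$$\int_0^\infty e^{-t}\sum_xe^{i\lambda\mathbf k\cdot x/\sqrt T}\,\mathbb E\big|(e^{-itTH_\lambda})_{x0}\big|^2\,dt\ \longrightarrow\ \int_0^\infty e^{-t}\int e^{-tD(E)|\mathbf k|^2}\nu(E)\,dE\,dt .$$

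The exponent $\beta$ is not optimized; in $d=2$ one expects the critical value to be $1/2$. Theorem 1 does not cover the borderline power $\alpha=1/2$. Theorem 3 is averaged over time and disorder.

### Method

We start from a deterministic absorbing medium and replace the absorption by the true potential, one site at a time. The squared resolvent entries define an electrical network. Revealing a site performs one step of Gaussian elimination in this network, with an error that is exactly linear in the scattering amplitude of that site. We show that these errors stay small as long as the classical resistances are small. For a decaying potential we reveal shells from the outside in, which makes the errors summable over all scales.

The analysis of random-order elimination by matrix martingales follows Kyng and Sachdeva [9]. Replacing absorption by disorder also drives [12], which controls the same three objects: the Ward network, fourth-power row sums, and the entrywise square of the resolvent. Related quantities appear in [1]. We use no result from these three papers.

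## 2. Resolvents and networks

Constants $c,C$ depend only on $d$, $I$, the law of $\omega_0$, and $\mu,K$ in (3) below. For a complex symmetric matrix, the Hermitian real and imaginary parts coincide with the entrywise ones.

Let $W$ be a potential with bounded $\operatorname{Im}W\le0$, let $z=E+i\eta$ with $\eta>0$, and put $\Gamma=\eta-\operatorname{Im}W$. Then $G=(H_0+W-z)^{-1}$ is symmetric and satisfies the Ward identity
$$\operatorname{Im}G=G\Gamma G^*=G^*\Gamma G.\tag{1}$$

**Lemma 4.** Let $\varphi\ge0$ and $\varphi(w)=0$. Suppose $|\varphi(x)-\varphi(y)|\le c\min(1,\Gamma_x,\Gamma_y)$ for all neighbours $x,y$, with $c$ small. Then
$$\sum_y\Gamma_ye^{2\varphi(y)}|G_{yw}|^2\le2\operatorname{Im}G_{ww}.$$

*Proof.* By truncation we may assume $\varphi$ is bounded. Put $u=G\delta_w$, pair the equation for $u$ with $e^{2\varphi}u$, and take imaginary parts. The hopping term is at most $\sum_{x\sim y}|e^{2\varphi(x)}-e^{2\varphi(y)}||u_xu_y|$. This is at most half of the left side. ∎

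**Lemma 5.** Let $\operatorname{Re}\zeta$ lie in a small neighbourhood of $I$, and let $0<y=\operatorname{Im}\zeta\le1$. Then
$$\operatorname{Im}g_\zeta(0)\ge c,\qquad|\partial_\zeta g_\zeta(0)|\le C,\qquad|g_\zeta(x)|\le C(1+|x|)^{-1/3}.$$
The even probability distribution $\Pi_\zeta(x)=y|g_\zeta(x)|^2/\operatorname{Im}g_\zeta(0)$ satisfies
$$\sum_xe^{cy|x|}\Pi_\zeta(x)\le C,\qquad1-\widehat\Pi_\zeta(q)\ge c\min(1,|q|^2/y^2)\quad(q\in[-\pi,\pi]^d).$$

*Proof.* The bounds at $x=0$ hold because $\nu$ is smooth and positive near $I$. The exponential moment follows from Lemma 4.

For $d=2$, the level curves of $\varepsilon$ near $I$ have nonvanishing curvature. A smooth energy cutoff and stationary phase give
$$g_\zeta(x)=\int\frac{F_x(e)}{e-\zeta}\,de+O(|x|^{-1}),\qquad|F_x|\le C|x|^{-1/2},\quad|F_x'|\le C|x|.$$
Subtracting $F_x(\operatorname{Re}\zeta)$ on $|e-\operatorname{Re}\zeta|\le|x|^{-2}$ bounds this by $C|x|^{-1/2}\log(2+|x|)$.

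For $d\ge3$, use $|g_\zeta(x)|\le\int_0^\infty\prod_j|J_{x_j}(2t)|\,dt$. The range $t\le|x|_\infty/4$ contributes an exponentially small amount. The classical bounds $|J_n(t)|\le\min(1,C|t^2-n^2|^{-1/4})$ [17, §§8.5, 13.74] give $\int_T^{2T}|J_n|^3\le CT^{-1/2}$. Hölder's inequality on dyadic intervals then gives $|g_\zeta(x)|\le C|x|^{-1/2}$.

For the last bound put $\Phi_q=\varepsilon(\cdot+q)-\varepsilon$. By Plancherel,
$$1-\widehat\Pi_\zeta(q)=\frac y{2\operatorname{Im}g_\zeta(0)}\int\frac{\Phi_q^2\,dp}{|\varepsilon-\zeta|^2\,|\varepsilon+\Phi_q-\zeta|^2}.\tag{2}$$
The function $\Phi_q$ lies in the span of the $\cos p_j$ and $\sin p_j$, with coefficient norm comparable to $|q|$. No nonzero element of this span vanishes on $\{\varepsilon=e\}$ for $e$ near $I$. Indeed, the reflections $p_j\mapsto-p_j$ force its sine coefficients to vanish. The vectors $(\cos p_j)_j$ fill an open piece of an affine hyperplane missing the origin, so its cosine coefficients vanish too.

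By compactness, $|\Phi_q|\ge c|q|$ on a ball of fixed radius centred on $\{\varepsilon=\operatorname{Re}\zeta\}$. The part of this ball where $|\varepsilon-\operatorname{Re}\zeta|\le y$ has measure at least $cy$. Restricting (2) to it proves the bound. ∎

### Setting

Let $L_0$ be large and put $L_k=L_{k-1}^2$, $B_k=\{|x|\le e^{L_k}\}$ and $B_{-1}=\emptyset$. Fix $n\ge0$ and write
$$\Lambda=B_n,\qquad R_0=e^{L_0},\qquad R=e^{L_n},\qquad\varrho_x=\max(|x|,R_0).$$
Fix $\mu\in[1/2,1)$. Let $s$ be a Lipschitz function on $[R_0,\infty)$, constant on $[R,\infty)$, with
$$r^{-\mu}\le s(r)\le(\log r)^{-2\beta},\qquad|rs'(r)|\le2Ks(r)\qquad(R_0\le r\le R).\tag{3}$$
Put $s_x=s(\varrho_x)$ and $V_x=\sqrt{s_x}\,\omega_x$. Fix $z=E+i\eta$ with $E\in I$ and $0<\eta\le\min s$. Let $m=g_z(0)$.

A *state* consists of a set $U\subset\Lambda$ and numbers $m_x$, $x\in U$, in the upper half-plane. The sites of $\Lambda\setminus U$ are *revealed* and have $W_x=V_x$. Every other site has $W_x=-s_xm_x$, where $m_x=m$ outside $\Lambda$. The *initial state*, marked by a superscript $0$, has $U=\Lambda$ and all $m_x=m$. The *final state* has $U=\emptyset$.

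We split $\Gamma$ into *channels*. Every site of $\mathbb Z^d$ carries a *time channel* of weight $\gamma=\eta$. Every unrevealed site $x$ also carries a *site channel*, again called $x$, of weight $\gamma_x=s_x\operatorname{Im}m_x$. For channels $a,b$, let $G_{ab}$ be the resolvent entry between their sites. By (1), the symmetric matrix
$$S=1+2i\big(\sqrt{\gamma_a\gamma_b}\,G_{ab}\big)$$
is unitary, and $\sum_b\gamma_b|G_{ab}|^2=\operatorname{Im}G_{aa}$.

The set $\mathcal V$ of *vertices* consists of the site channels of $U$ and the time channels of $B_0$. Functions on $\mathcal V$ are extended by zero to all other channels. Define
$$\mathcal E(\phi)=\frac12\sum_{a,b}\gamma_a\gamma_b|G_{ab}|^2(\phi_a-\phi_b)^2=\sum_a\gamma_a\operatorname{Im}G_{aa}\,\phi_a^2-\sum_{a,b}\gamma_a\gamma_b|G_{ab}|^2\phi_a\phi_b.\tag{4}$$
The *trace* of $\mathcal E^0$ on $\mathcal V\subset\mathcal V^0$ is
$$\mathcal E^0_{\mathcal V}(\phi)=\min\{\mathcal E^0(\chi):\chi\in\mathbb R^{\mathcal V^0},\ \chi|_{\mathcal V}=\phi\}.$$
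We also use the matrix
$$N=\big(\delta_{xy}-\sqrt{s_xs_y}\,G_{xy}^2\big)_{x,y\in U}.$$

**Lemma 6.** Let $w\in U$. Change $W_w$ by $u$, either by changing $m_w$ or by revealing $w$. In the latter case give the channel $w$ the new weight zero. Put $\mathsf t=u/(1+uG_{ww})$, $\psi=\phi-\phi_w$ and $\xi_a=\sqrt{\gamma_a}\,G_{aw}\psi_a$. Then the new form is
$$\mathcal E'(\phi)=\mathcal E(\phi)+\operatorname{Re}\big(i\,\mathsf t\,\xi^TS^*\xi\big)-|\mathsf t|^2\Big(\sum_a\gamma_a|G_{aw}|^2\psi_a\Big)^2 .$$

*Proof.* We have $G'_{ab}=G_{ab}-\mathsf tG_{aw}G_{wb}$. Let $\Delta_{ab}$ be the change in $\gamma_a\gamma_b|G_{ab}|^2$. It is absolutely summable by Lemma 4, so
$$\mathcal E'(\phi)-\mathcal E(\phi)=\sum_a\psi_a^2\sum_b\Delta_{ab}-\sum_{a,b}\Delta_{ab}\psi_a\psi_b .$$
Since $\psi_w=0$, the Ward identities for $G$ and $G'$ show that the first term equals
$$-\sum_a\gamma_a\psi_a^2\operatorname{Im}(\mathsf tG_{aw}^2)=\operatorname{Re}(i\mathsf t\,\xi^T\xi).$$
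Expanding $|G'_{ab}|^2$, the second term, with its sign, equals
$$2\operatorname{Re}\Big(\mathsf t\sum_{a,b}\xi_a\sqrt{\gamma_a\gamma_b}\,\overline{G_{ab}}\,\xi_b\Big)-|\mathsf t|^2\Big(\sum_a\gamma_a|G_{aw}|^2\psi_a\Big)^2 .$$
Finally, $iS^*=i+2(\sqrt{\gamma_a\gamma_b}\,\overline{G_{ab}})$. ∎

All three theorems follow from the next estimate, which is uniform in $n$ and $z$.

**Proposition 7.** If $L_0$ is large enough, then with probability at least $1-e^{-cL_0^2}$ the final state satisfies
$$\max_{x\in B_0}|G_{xx}-m|\le L_0^{-2},\qquad(1-L_0^{-1})\,\mathcal E^0_{\mathcal V}\le\mathcal E\le(1+L_0^{-1})\,\mathcal E^0_{\mathcal V}.$$

## 3. The initial network

On the channels of the initial state define
$$P(a,b)=\frac{\gamma_b|G^0_{ab}|^2}{\operatorname{Im}G^0_{aa}},\qquad\pi_a=\gamma_a\operatorname{Im}G^0_{aa}.$$
Then $P$ is a Markov kernel, reversible for $\pi$, and $\mathcal E^0(\chi)=\langle\chi,(1-P)\chi\rangle_\pi$. The value $P\chi(a)$ depends only on the site of $a$.

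Fix $0\le k\le n$ and put
$$L=L_k,\qquad\theta=L^{-100},\qquad\Omega_k=\{x\in\Lambda:\varrho_x\ge\tfrac12e^{\sqrt L}\}.$$
Thus $\Omega_0=\Lambda$ and $B_k\setminus B_{k-1}\subset\Omega_k$. Two sites or channels are *near* if their distance is at most $\theta^{-3}$. Within distance $2\theta^{-3}$ of $\Omega_k$ we have $s_x\le CL^{-\beta}$. Hence
$$\sum_{x\in B}s_x\le\theta^2\quad\text{for every ball $B$ of radius $\theta^{-3}$ that meets }\Omega_k.\tag{5}$$

**Lemma 8.** For large $L_0$ and all $\chi\in\mathbb R^{\mathcal V^0}$:

**(a)** $|G^0_{xy}|\le C$ and $\pi_a\asymp\gamma_a$ everywhere. If $w\in\Omega_k$, then $|G^0_{ww}-m|\le\theta$, and $|G^0_{wy}|\le C\theta$ for $y$ not near $w$.

**(b)** $\operatorname{Re}N^0\ge1/3$.

**(c)** $\sum_{w\in\Omega_k}\sum_{a\text{ near }w}s_w\gamma_a(\chi_a-\chi_w)^2\le\theta^2\mathcal E^0(\chi)$.

**(d)** $|P\chi(w)|^2\le\theta^2\mathcal E^0(\chi)$ for $w\in\Omega_k$.

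*Proof.* Here $o(1)$ refers to $L_0\to\infty$. Put $\kappa=(1-\mu)/2$.

*Freezing the coefficients.* Fix $x_0\in\mathbb Z^d$ and put $\rho=\varrho_{x_0}$, $\sigma=s_{x_0}$ and $\zeta=z+m\sigma$. Then $\operatorname{Im}\zeta\asymp\sigma\ge\rho^{-\mu}$. For $|x-x_0|\le\rho^{1-\kappa}$, the resolvent identity gives
$$G^0_{xy}-g_\zeta(x-y)=m\sum_wu_w\sqrt{s_w}\,G^0_{wy},\qquad u_w=g_\zeta(x-w)\frac{s_w-\sigma}{\sqrt{s_w}} .$$
We have $\|u\|_2\le C\rho^{-\kappa}$. Indeed, $|s_w/\sigma-1|\le C\rho^{-\kappa}$ when $|w-x|\le\rho^{1-\kappa}$. The other $w$ are negligible by the exponential moment in Lemma 5, since $\sigma\rho^{1-\kappa}\ge\rho^\kappa$ and $s_w\ge\varrho_w^{-1}$.

By (1), the right side is at most $C\rho^{-\kappa}|G^0_{yy}|^{1/2}$. Taking $y=x=x_0$ shows that all diagonal entries are bounded. Unitarity of $S$ gives $\|\sqrt s\,G^0\sqrt s\|\le C$. Therefore
$$\sup_y|G^0_{xy}-g_\zeta(x-y)|+\big\|\sqrt s\,G^0_{x\,\cdot}-\sqrt\sigma\,g_\zeta(x-\cdot)\big\|_2\le C\rho^{-\kappa}.\tag{6}$$
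The same holds with the weights $\Gamma,\operatorname{Im}\zeta$ in place of $s,\sigma$. So the displacement in one $P$-step from $x$ has law within $C\rho^{-\kappa}$ of $\Pi_\zeta$ in total variation.

Part (a) follows from (6) and Lemma 5. Also,
$$\sum_ys_y(\operatorname{Re}G^0_{xy})^2=\frac\sigma2\Big(\frac{\operatorname{Im}g_\zeta(0)}{\operatorname{Im}\zeta}+\operatorname{Re}\partial_\zeta g_\zeta(0)\Big)+o(1)\le\frac12+o(1).$$
The matrix $((\operatorname{Im}G^0_{xy})^2)$ is nonnegative by the Schur product theorem. Since $\operatorname{Re}(G_{xy}^2)=(\operatorname{Re}G_{xy})^2-(\operatorname{Im}G_{xy})^2$, the Schur test proves (b).

*A gradient inequality.* Let $R_0\le\rho\le10R$ and put
$$\mathcal R_\rho=\{\rho/4\le\varrho_x\le4\rho\},\qquad\sigma=s(\rho),\qquad\tau=\log^2\sigma,\qquad\ell=\sigma^{-9/10}.$$
On $\mathcal R_\rho$ we have $s_x\asymp\sigma$. Let $X_t$ be the rate-one chain with kernel $P$, and let $F_a=(\mathbb E_a(\chi(X_\tau)-\chi_a)^2)^{1/2}$. We claim that
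$$\sum_a\gamma_aF_a^2\le C\tau\,\mathcal E^0(\chi),\qquad|\chi_a-\chi_b|\le2(F_a+F_b),\tag{7}$$
the second bound holding for channels $a,b$ over $\mathcal R_\rho$ at distance at most $\ell$. The first bound follows from $1-e^{-\tau(1-P)}\le\tau(1-P)$. For the second, it suffices to couple the chains from $a$ and $b$ so that they agree at time $\tau$ with probability at least $1/2$.

Freeze the coefficients at the site of $a$. Let $h$ be the law at time $\tau$ of the rate-one walk with steps $\Pi_\zeta$, so that $\hat h=e^{-\tau(1-\widehat\Pi_\zeta)}$. Lemma 5 and Plancherel give
$$\|h-h(\cdot-y)\|_2\le C|y|\sigma^{1+d/2}.$$
With probability $1-o(1)$, the walk makes at most $2\tau$ steps, each of length at most $\tau/\sigma$. Cauchy–Schwarz on a ball of radius $3\tau^2/\sigma$ therefore gives
$$\|h-h(\cdot-y)\|_1\le C\ell\sigma\tau^d+o(1)=o(1)\qquad(|y|\le\ell).$$
We have $\tau^2/\sigma=o(\rho^{1-\kappa})$ and $\tau\rho^{-\kappa}=o(1)$. So the position of each true chain can be coupled to a frozen walk with failure probability $o(1)$. After at least one jump, the conditional law of the channel given its site does not depend on the starting point. This proves (7).

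*Proof of (c).* Cover the near pairs by regions $\mathcal R_\rho$, with $\rho$ running through a dyadic sequence starting at $\max(R_0,\frac12e^{\sqrt L})$. In each region $\ell\ge\theta^{-3}$. By (7), each contributes at most
$$C\theta^{-3d}\sigma\tau\,\mathcal E^0(\chi)\le\theta^{-3d}(\log\rho)^{-\beta}\mathcal E^0(\chi).$$
The sum is at most $CL^{300d+(1-\beta)/2}\mathcal E^0(\chi)\le\theta^2\mathcal E^0(\chi)$.

*Proof of (d).* Assume $\mathcal E^0(\chi)\le1$. For a cube $\square\subset\mathcal R_\rho$ of side $b\ge c\ell$, let $\chi_\square$ be the mean of $\chi$ over its site channels. Divide $\square$ into boxes whose sides are comparable to a small multiple of $\ell$. Apply (7) within boxes and between adjacent boxes, and apply the discrete Poincaré inequality to the box means. Since $d\ge2$, this gives
$$\frac1{|\square|}\sum_{x\in\square}|\chi_x-\chi_\square|^2\le C\frac{b^{2-d}}{\ell^2}\sum_{x\in\square}F_x^2\le\frac{C\tau}{\sigma\ell^2}\le C\sigma^{2/3}.\tag{8}$$

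Now let $\rho=\varrho_w$, and let $a$ be a channel within distance $\rho/2$ of $w$. Take a cube $\square$ containing $a$, of diameter between $\ell/2$ and $\ell$. By (7), $|\chi_a-\chi_\square|\le2F_a+C\sigma^{1/3}$.

Double this cube $O(\log\rho)$ times, until its diameter is about $\rho/8$. Then move radially outward through cubes of diameter about $\varrho/8$, until the cube lies outside $\Lambda$, where $\chi=0$. This takes $O(1)$ cubes per dyadic scale, with consecutive cubes overlapping in a fixed fraction of their volumes. Adding the differences of consecutive means and using (8) and (3), we get
$$|\chi_a|\le2F_a+C(\log\rho)^{1-2\beta/3}\le2F_a+\theta/3 .$$

Next, split the sum below at distance $\sigma^{-1/(2d)}$ from $w$. Lemma 5 and (6) give
$$\sum_{|a-w|\le\rho/2}\gamma_a|G^0_{wa}|^4\le C(\sigma^{1/(3d)}+\rho^{-2\kappa}).$$
By Cauchy–Schwarz and (7),
$$\sum_{|a-w|\le\rho/2}P(w,a)F_a\le C(\sigma^{1/(4d)}+\rho^{-\kappa})^{1/2}\le CL^{-125}.$$

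Finally, apply Lemma 4 with $\varphi=c\sigma\min(|\cdot-w|,\rho/2)$. The remaining channels have total $P(w,\cdot)$-mass $p\le Ce^{-c\rho^{2\kappa}}$. By Cauchy–Schwarz they contribute at most $p|\chi_w|+(2p/\pi_w)^{1/2}$. This is $o(\theta)$, because $|\chi_w|\le\rho$ and $\pi_w\ge c/\rho$. Altogether $|P\chi(w)|\le\theta$. ∎

By (d) with $k=0$, the form $\mathcal E^0$ is positive definite on $\mathbb R^{\mathcal V^0}$.

## 4. Proof of Proposition 7

For $x\in B_k\setminus B_{k-1}$, replace $V_x$ by $V_x\mathbf 1(|\omega_x|\le L_k^2)$. With probability at least $1-e^{-cL_0^2}$, this changes no value.

We reveal the shells $B_k\setminus B_{k-1}$ in the order $k=n,n-1,\dots,0$. With $L=L_k$, the induction hypothesis at the start of stage $k$ is
$$\max_{x,y\in B_k}|G_{xy}-G^0_{xy}|\le L^{-60},\qquad\operatorname{Re}N\ge\tfrac13-L^{-2},\qquad|\mathcal E-\mathcal E^0_{\mathcal V}|\le L^{-2}\mathcal E^0_{\mathcal V}.\tag{H}$$
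It holds for $k=n$ by Lemma 8. Fix a stage and condition on a past satisfying (H). Write $N_{\rm in}$ and $\mathcal E_{\rm in}$ for the starting values. Recall that $\theta=L^{-100}$, and put $\delta=L^{-30}$.

### The process

Give each site of the shell an independent rate-one exponential clock, and reveal the site when its clock rings. Let $A$ be the set of shell sites not yet revealed. Between rings, let
$$\dot m_w=L^2f_w,\qquad f_w=G_{ww}-m_w\qquad(w\in A).$$
This keeps $m_w$ in the upper half-plane. On $B_{k-1}$ we keep $m_x=m$. Except with probability $e^{CL-L^2}$, all clocks ring before time $L^2$.

Let $X$ be either $N$ or the matrix of $\mathcal E$. Write $X/w=X-X_{\cdot w}X_{w\cdot}/X_{ww}$ for the Schur complement, padding all matrices with zeros. Define $\widetilde X$ as the current $X$ plus all the terms $X_{\cdot w}X_{w\cdot}/X_{ww}$, each evaluated just before a past ring $w$ of this stage. At a ring, $\widetilde X$ jumps by $X_{\rm new}-X/w$. Between rings it evolves as $X$ does.

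Any vector on the current indices has an extension annihilated by all the added terms: choose its values at the eliminated indices in reverse order. For $\mathcal E$ the added terms are nonnegative. Consequently:

- $\mathcal E\le\widetilde{\mathcal E}$, and $\mathcal E$ is the trace of $\widetilde{\mathcal E}$ on the current vertices;
- $\operatorname{Re}\widetilde N\ge c>0$ implies $\operatorname{Re}N\ge c$.

For $x\in B_k$ put $Y_x=\sum_{w\in A}s_w|G_{xw}|^4$. Let $t_*$ be the first time at which one of the following fails, for some $x,y\in B_k$ or $w\in A$:
$$\begin{gathered}|G_{xy}-G^0_{xy}|<\delta,\qquad|m_w-m|<\delta,\qquad Y_x<L^{-80},\\ \|\widetilde N-N_{\rm in}\|<L^{-2},\qquad\|\mathcal E_{\rm in}^{-1/2}\widetilde{\mathcal E}\,\mathcal E_{\rm in}^{-1/2}-1\|<L^{-2}.\end{gathered}\tag{B}$$
We will improve all these bounds on $[0,t_*\wedge L^2]$.

Before $t_*$, we have $\gamma_x\asymp s_x$ on $U$, $|f_w|\le3\delta$, and $\operatorname{Re}N\ge1/4$. For $x,y\in B_k$,
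$$|G_{xy}|\le C,\qquad\sum_a\gamma_a|G_{xa}|^2\le C,\qquad|G_{xw}|\le2\delta\ \text{ if $w\in A$ is not near $x$}.\tag{9}$$
The matrix $\mathsf G=(\sqrt{s_xs_y}\,G_{xy})_{x,y\in U}$ has norm at most $C$, since $S$ is unitary.

Revealing $w$ changes $W_w$ by $u=V_w+s_wm_w$. The truncated variable satisfies $|V_w|\le\theta$, $\mathbb EV_w=O(\theta s_w)$ and $\mathbb EV_w^2=s_w+O(\theta s_w)$; here we use $s_w\ge e^{-L}$. Expanding $\mathsf t_w=u/(1+uG_{ww})$ and averaging over $V_w$ gives
$$\begin{gathered}|\mathsf t_w|\le C\theta,\qquad\mathbb E|\mathsf t_w|^2\le Cs_w,\\ \mathbb E\mathsf t_w=-s_wf_w+O(\theta s_w),\qquad\mathbb E\mathsf t_w^2=s_w+O(\theta s_w).\end{gathered}\tag{10}$$

For a process $X$, let $\Delta_wX$ be its jump if $w$ rings. Its *drift* is $\mathcal DX=\dot X+\sum_{w\in A}\mathbb E\Delta_wX$, and its *variance rate* is $\|\sum_{w\in A}\mathbb E(\Delta_wX)^*\Delta_wX\|$. In particular,
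$$\mathcal DG_{xy}=\sum_{w\in A}s_w\big((1+L^2)f_w+O(\theta)\big)G_{xw}G_{wy},\tag{11}$$
where the $O(\theta)$ term depends only on $w$.

We use the matrix Freedman inequality [16]. It applies to a martingale of $j\times j$ matrices, started at zero, with increments of norm at most $b$ and both predictable quadratic variations of norm at most $v$. The norm of such a martingale ever reaches $t$ with probability at most $2j\exp(-t^2/(2v+2bt/3))$. This gives the following.

**(M)** *Let $X$ be scalar or symmetric-matrix valued, of dimension at most $e^{CL}$. Suppose that before $t_*$ its possible jumps are $O(\epsilon)$ and its variance rate is $O(\epsilon^2)$. Then, except with probability $e^{CL-L^2}$, the martingale $X_t-X_0-\int_0^t\mathcal DX$ is $O(L^2\epsilon)$ on $[0,t_*\wedge L^2]$.*

To deduce (M), sample on a fine mesh, stop also when two rings fall in one mesh interval, and let the mesh size tend to zero. We use (M) for at most $e^{CL}$ processes.

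### Step 1. The network

Put $e_w(\phi)=\sum_a\gamma_a|G_{aw}|^2(\phi_a-\phi_w)^2$. By (4) and (B),
$$\sum_{w\in A}s_we_w(\phi)\le C\mathcal E(\phi)\le C\mathcal E_{\rm in}(\phi).\tag{12}$$
Let $\bar\phi_w$ be the mean of $\phi_a$ over $a\ne w$ with weights $\gamma_a|G_{aw}|^2$. The total weight is comparable to $1$. The choice $\phi_w=\bar\phi_w$ minimizes both $\mathcal E(\phi)$ and $e_w(\phi)$. Let $\xi_w(\phi)$ be the vector $\xi$ of Lemma 6 for this choice. Then
$$\|\xi_w(\phi)\|^2+c(\phi_w-\bar\phi_w)^2\le e_w(\phi).$$
For this choice the last term in Lemma 6 vanishes. Hence, as a bilinear form,
$$\Delta_w\widetilde{\mathcal E}(\phi,\chi)=\operatorname{Re}\big(i\,\mathsf t_w\,\xi_w(\phi)^TS^*\xi_w(\chi)\big).\tag{13}$$
Lemma 6 also bounds the derivative between rings. With (10) and (12), this yields
$$|\mathcal D\widetilde{\mathcal E}(\phi)|\le\sum_{w\in A}(|\mathbb E\mathsf t_w|+s_w|\dot m_w|)\,e_w(\phi)\le CL^2\delta\,\mathcal E_{\rm in}(\phi).$$

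We now bound the jumps. Let $\mathcal E_{\rm in}(\phi)\le1$ and $\mathcal E_{\rm in}(\chi)\le1$. By (H), both functions extend to $\mathcal V^0$ with $\mathcal E^0\le2$. Write $\chi=(1-P)\chi+P\chi$. The first term has $\ell^2(\pi)$-norm at most $2$. By Lemma 8(d), the second is at most $2\theta$ over $\Omega_k$ and at most $1$ over $\Lambda$.

The region $\Lambda\setminus\Omega_k$ is shielded by unrevealed sites. It is empty if $k=0$. Otherwise put $\rho=e^{\sqrt L}$ and note that $\Gamma\ge c\rho^{-\mu}$ on $B_{k-1}$. Lemma 4, with $\varphi(y)=c\rho^{-\mu}(\rho-1-|y|)_+$, gives
$$\sum_{a\text{ over }\Lambda\setminus\Omega_k}\gamma_a|G_{aw}|^2\le Ce^{-c\rho^{1-\mu}}\le\theta^2\qquad(w\in A).$$
Together with (9), these bounds imply
$$\sum_{a\text{ not near }w}\gamma_a|G_{aw}|^2\chi_a^2\le C\delta^2,\qquad\sum_{a\text{ near }w}\gamma_a|G_{aw}|^2\chi_a^2\le C.$$
By (5) and Cauchy–Schwarz, $|\bar\chi_w|\le C\delta$.

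Split $\xi_w=\xi_w'+\xi_w''$, where $\xi_w'$ is the restriction to the vertices near $w$. We have shown that $\|\xi_w'(\chi)\|\le C$ and $\|\xi_w''(\chi)\|\le C\delta$, and the same holds for $\phi$. By (5) and (9), the columns of $S^*-1$ indexed by the near vertices have total Hilbert–Schmidt norm $O(\theta)$. Thus
$$\sup_{\mathcal E_{\rm in}(\chi)\le1}|\xi_w(\phi)^TS^*\xi_w(\chi)|\le C\delta\|\xi_w(\phi)\|+C\|\xi_w'(\phi)\|.\tag{14}$$
Lemma 8(c), (5) and (12) give
$$\sum_{w\in A}s_w\|\xi_w'(\phi)\|^2\le C\sum_{w\in A}\sum_{a\text{ near }w}s_w\gamma_a(\phi_a-\phi_w)^2+C\theta^2\sum_{w\in A}s_w(\phi_w-\bar\phi_w)^2\le C\theta^2 .$$
By (10) and (12)–(14), the matrix $\mathcal E_{\rm in}^{-1/2}\widetilde{\mathcal E}\,\mathcal E_{\rm in}^{-1/2}$ therefore has jumps $O(\theta)$ and variance rate $O(\delta^2)$. By (M) and the drift bound, it stays within $CL^4\delta=CL^{-26}$ of the identity.

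### Step 2. The matrix $N$

For $w\in A$, define on $U$
$$\mathsf D_w=\operatorname{diag}(G_{xw}\mathbf 1_{x\ne w}),\qquad\mathsf v_w=(\sqrt{s_x}\,G_{xw}^2\mathbf 1_{x\ne w})_x .$$
The rank-one formula gives
$$\Delta_w\widetilde N=2\mathsf t_w\mathsf D_w\mathsf G\mathsf D_w+c_w\mathsf v_w\mathsf v_w^T,\qquad c_w=\frac{s_w}{1-s_wG_{ww}^2}-\mathsf t_w^2 .$$
By (10), $|c_w|\le C\theta^2$, $|\mathbb Ec_w|\le C\theta s_w$ and $\mathbb E|c_w|^2\le C\theta^2s_w$. By (9) and the Schur test, $\|\mathsf v_w\|\le C$, and the matrix with columns $\sqrt{s_w}\,\mathsf v_w$ has norm at most $C$. So the second term contributes $O(\theta)$ to the jumps and the drift, and $O(\theta^2)$ to the variance rate.

The rows of $\mathsf G$ near $w$ have total Hilbert–Schmidt norm $O(\theta)$. Hence $\|\mathsf D_w\mathsf G\|\le C\delta$ by (9). Also $\sum_ws_w\mathsf D_w^*\mathsf D_w\le C$. So the first term has jumps $O(\theta)$ and variance rate $O(\delta^2)$.

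The first term and the motion between rings together have drift with entries
$$-2\sqrt{s_xs_y}\,G_{xy}\big(\mathcal DG_{xy}+O(\theta|G_{xy}|)\big),$$
where the error accounts for $w\in\{x,y\}$. By (11) and $\|\mathsf G\|\le C$, we have $\sum_{y\in U}s_y|\mathcal DG_{xy}|^2\le CL^4\delta^2$. The Schur test bounds this drift by $CL^2\delta$. Now (M) gives $\|\widetilde N-N_{\rm in}\|\le CL^{-26}$.

### Step 3. Fourth moments

Fix $x\in B_k$. Let $u_w=|G_{xw}|^2$ on the site channels of $A$, and let $u=0$ on all other channels. Then $\sum_a\pi_au_a\le C$ and $\|u\|_\pi^2\asymp Y_x$.

By (H) and (B), there is $\chi\in\mathbb R^{\mathcal V^0}$ that agrees with $u$ on the current vertices and satisfies $\mathcal E(u)\ge(1-L^{-1})\mathcal E^0(\chi)$. Since $u\ge0$, we have $\mathcal E^0(u)\le\|u\|_\pi^2$. Cauchy–Schwarz for $\mathcal E^0$ and Lemma 8(d) give
$$\|u\|_\pi^2=\langle u,(1-P)\chi\rangle_\pi+\langle u,P\chi\rangle_\pi\le(\|u\|_\pi+C\theta)\,\mathcal E^0(\chi)^{1/2}.$$
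Hence $\mathcal E(u)\ge(1-L^{-1})\|u\|_\pi^2-C\theta$. In the last expression of (4), the first sum is $(1+O(\delta))\|u\|_\pi^2$. The second sum must therefore be small:
$$\sum_{y,w\in A}s_ys_w|G_{xy}|^2|G_{yw}|^2|G_{wx}|^2\le CL^{-1}Y_x+C\theta.\tag{15}$$

Put $Z_w=\sum_{y\in A}s_y|G_{xy}|^2\,\overline{G_{xy}}\,G_{yw}$. By (5), (9) and $\|\mathsf G\|\le C$,
$$|Z_w|\le C,\qquad\sum_{w\in A}s_w|Z_w|^2\le C\sum_{y\in A}s_y|G_{xy}|^6\le C\delta^4 .$$
Between rings, $\dot Y_x=4\operatorname{Re}\sum_ws_w\dot m_wG_{xw}Z_w$. At a ring, use
$$|g+h|^4=|g|^4+4|g|^2\operatorname{Re}(\bar gh)+O(|g|^2|h|^2+|h|^4)$$
to obtain
$$\begin{aligned}\Delta_wY_x={}&-(1+O(\theta))\,s_w|G_{xw}|^4-4\operatorname{Re}(\mathsf t_wG_{xw}Z_w)\\&+O\Big(|\mathsf t_w|^2|G_{xw}|^2\Big[\theta^2+\sum_{y\in A}s_y|G_{xy}|^2|G_{yw}|^2\Big]\Big).\end{aligned}$$
By (10), (15) and Cauchy–Schwarz,
$$\mathcal DY_x\le-Y_x+CL^{-1}Y_x+CL^2\delta^3+C\theta\le CL^2\delta^3 .$$
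The jumps are $O(\theta)$. Separating the $w$ near $x$ from the others bounds the variance rate by
$$C\sum_{w\in A}s_w|G_{xw}|^2|Z_w|^2+C\theta^2\le C\delta^6 .$$
Initially $Y_x\le CL^{-120}$, by (H), (5) and Lemma 8(a). So (M) gives
$$Y_x\le CL^{-120}+CL^4\delta^3\le CL^{-86}.$$

### Step 4. Resolvent entries

The entry $G_{xy}$ has jumps $O(\theta)$ and variance rate at most $C\sqrt{Y_xY_y}\le CL^{-80}$. By (M), its martingale part $M_{xy}$ is $O(L^{-38})$.

Let $Q=(s_wG_{xw}^2)_{x,w\in A}$. The quantity $h_x=f_x-M_{xx}$ is continuous while $x\in A$. By (11),
$$\dot h=\big((1+L^2)Q-L^2\big)h+O(L^{-36}),\qquad\|h(0)\|_\infty\le2L^{-60},$$
with the error measured in $\ell^\infty$. At each ring one coordinate is deleted.

We bound the propagator of this linear system over a time $t$ in two ways. By (1) and (B), $\|Q\|_{\infty\to\infty}\le1+C\delta$, so its $\ell^\infty$-norm is at most $e^{2t}$. Since $\operatorname{Re}N\ge1/4$, we have $\operatorname{Re}Q\le3/4$ on the weighted space $\ell^2(A,s)$, so its norm there is at most $e^{-L^2t/5}$. Deleting coordinates increases neither norm, and the two norms are equivalent up to a factor $e^{CL}$. The $\ell^\infty$-norm of the propagator is therefore at most
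$$\min(e^{2t},e^{CL-L^2t/5})\le Ce^{-t}.$$
Duhamel's formula gives $\|f\|_\infty\le CL^{-36}$. Integrating $\dot m_w=L^2f_w$ and (11) over a time at most $L^2$ yields
$$|m_w-m|+|G_{xy}-G^0_{xy}|\le CL^{-32}.$$

### Conclusion

Except with probability $e^{CL-L^2}$, every quantity in (B) is at most half its threshold on the closed interval $[0,t_*\wedge L^2]$. By right-continuity, $t_*>L^2$. So (B) holds when the whole shell has been revealed.

Since $L_k=L_{k-1}^2$, and taking traces preserves inequalities between forms, (B) and (H) imply (H) for stage $k-1$. For $k=0$, together with Lemma 8(a), they imply the conclusion of the proposition. The failure probabilities sum to at most $e^{-cL_0^2}$. ∎

## 5. Proofs of the theorems

Let $G$ and $G'$ be resolvents as in (1), at the same $z$, whose potentials agree on $\Lambda$. Then $\mathbf 1_\Lambda G'-G\mathbf 1_\Lambda=G[H_0,\mathbf 1_\Lambda]G'$. By Lemma 4, the entries of both resolvents are at most $C\eta^{-1}e^{-c\eta|x-y|}$. Hence
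$$|G_{xy}-G'_{xy}|\le e^{-cR^{1-\mu}}\qquad(|x|,|y|\le R/2,\ \eta\ge R^{-\mu}).\tag{16}$$

### Proof of Theorem 1

Take $\mu=\max(2\alpha,1/2)$ and $s=v^2$ on $[R_0,R]$. The operator $H'=H_0+v(\varrho_x)\omega_x$ differs from $H$ by finite rank. Apply Proposition 7 and (16) with $\eta=e^{-\mu L_n}$, and let $n\to\infty$. Finite boundary values of the resolvent entries exist for almost every $(E,\omega)$. So for almost every $E\in I$ and every $x\in B_0$,
$$\mathbb P\big(\operatorname{Im}(H'-E-i0)^{-1}_{xx}\ge c\big)\ge1-e^{-cL_0^2}.\tag{17}$$

Let $\Sigma(H)$ be the set of $E$ at which some diagonal resolvent entry has a finite boundary value with positive imaginary part. This is an essential support of the a.c. spectrum. By the Kato–Rosenblum theorem, $\Sigma(H)=\Sigma(H')$ up to a null set. Thus $\mathbb E|I\setminus\Sigma(H)|\le|I|e^{-cL_0^2}$. Let $L_0\to\infty$, and exhaust the band, up to finitely many points, by intervals $I$. The potential tends to zero almost surely, so the essential spectrum is $[-2d,2d]$. This proves the first assertion.

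Suppose now that $\omega_0$ has a density. The rest is a standard argument; compare [7, 15]. Fix $x$, take $B_0\ni x$, and construct $H'$ with independent copies of the $\omega_y$, $y\in B_0$. Then $H=H'+u$, where the diagonal matrix $u$ on $B_0$ has a density conditionally on $H'$. Let $F$ be the $B_0$-block of $(H'-E-i0)^{-1}$. For almost every $u$,
$$\operatorname{Im}(H-E-i0)^{-1}_{xx}=\operatorname{Im}\big((1+Fu)^{-1}F\big)_{xx}.$$
On the event in (17), this rational function of $u$ is nonzero at $u=0$, hence nonzero almost everywhere. Let $L_0\to\infty$. It follows that, almost surely, $(H-E-i0)^{-1}_{xx}$ is finite and nonreal for almost every $E\in(-2d,2d)$.

Fix the potential away from $x$, and fix one value at $x$ for which this holds. Let $Z\subset(-2d,2d)$ be the exceptional null set of energies. Let $\mathfrak m_t$ be the spectral measure of $\delta_x$ when the potential at $x$ equals $t$. By the rank-one formula, the Borel transform of $\mathfrak m_t$ has finite boundary values on $(-2d,2d)\setminus Z$ for every real $t$. So the singular part of $\mathfrak m_t$ in the band is carried by $Z$. Spectral averaging [15] gives $\int\mathfrak m_t(Z)\,dt=|Z|=0$. Hence this singular part vanishes almost surely, for every $x$. ∎

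### Proof of Theorem 2

Take $n=0$, $L_0=\lambda^{-1/\beta}$, $s\equiv\lambda^2$ and $\mu=1/2$. Then $R=R_\lambda$ and (3) holds. For each admissible $z$, Proposition 7 and (16) give
$$|(H_\lambda-z)^{-1}_{00}-g_z(0)|\le2L_0^{-2}$$
except with probability $e^{-cL_0^2}$. Take a union bound over the translates $|x|\le R$ and over a net of mesh $R^{-2}$ in $z$. The resolvent is $R$-Lipschitz in this range of $z$, so the first assertion follows. For the second, use $|\psi(x)|^2\le\eta\operatorname{Im}(H_\lambda-E-i\eta)^{-1}_{xx}$ with $\eta=R^{-1/2}$. ∎

### Proof of Theorem 3

Keep the parameters of the last proof. Put $\eta=1/(2T)$, $q=\lambda\mathbf k/\sqrt T$ and $G^\lambda=(H_\lambda-z)^{-1}$. Then $\eta=o(\lambda^2)$ and $|q|=o(\lambda^2)$. All errors below are uniform for $E\in I$. The exceptional event of Proposition 7 is negligible in the expectations below, since $\eta^{-1}e^{-cL_0^2}\to0$. In particular,
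$$\mathbb E\operatorname{Im}G^\lambda_{00}=\pi\nu(E)+o(1).$$

Let $B=\{|x|\le R/2\}$, and put $\phi_x=e^{iq\cdot x}\mathbf 1_B(x)$ on the time channels. We extend all forms to complex functions as Hermitian forms. By (4), (16) and translation invariance, the final network satisfies
$$\frac{\mathbb E\,\mathcal E(\phi)}{\eta|B|}=\pi\nu(E)-\eta\sum_xe^{iq\cdot x}\,\mathbb E|G^\lambda_{x0}|^2+o(1).\tag{18}$$
The boundary error here is $O(\eta^{-2}/R)$, by Lemma 4.

The initial network is translation invariant. Put $\zeta=z+m\lambda^2$ and $\gamma=\lambda^2\operatorname{Im}m$. For values $u$ on the site channels and $\phi$ on the time channels,
$$\mathcal E^0(u,\phi)=\operatorname{Im}g_\zeta(0)\int\Big(\gamma|\hat u|^2+\eta|\hat\phi|^2-\frac{\widehat\Pi_\zeta}{\gamma+\eta}|\gamma\hat u+\eta\hat\phi|^2\Big)dp .$$
The integrand is minimized by $\hat u=\Theta\hat\phi$, with minimum $\eta(1-\Theta)|\hat\phi|^2$, where
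$$\Theta=\frac{\eta\widehat\Pi_\zeta}{\eta+\gamma(1-\widehat\Pi_\zeta)} .$$
This gives a lower bound for $\mathcal E^0_{\mathcal V}(\phi)$. The choice $u=\Theta(q)\phi$, which is supported in $\Lambda$, gives an upper bound.

After division by $\eta$, the multipliers of $|\hat\phi|^2$ in the two bounds agree at $q$, and both are $C/\eta$-Lipschitz. Under the probability measure $|\hat\phi|^2dp/|B|$, the mean distance from $q$ is $O(R^{-1/2})$. Therefore
$$\frac{\mathcal E^0_{\mathcal V}(\phi)}{\eta|B|}=\pi\nu(E)(1-\Theta(q))+o(1).\tag{19}$$

Since $|q|=o(\gamma)$ and $\operatorname{Im}\zeta\sim\gamma\sim\pi\nu(E)\lambda^2$, formula (2) and lattice symmetry give
$$1-\widehat\Pi_\zeta(q)=(1+o(1))\frac{|q|^2}{4\nu(E)\gamma^2}\int(\partial_1\varepsilon)^2\delta(\varepsilon-E)\,dp .$$
Hence $\Theta(q)\to(1+D(E)|\mathbf k|^2)^{-1}$. By Proposition 7, (18) and (19) differ by $o(1)$. Thus
$$\frac\eta\pi\sum_xe^{iq\cdot x}\,\mathbb E|G^\lambda_{x0}|^2\longrightarrow\frac{\nu(E)}{1+D(E)|\mathbf k|^2}.\tag{20}$$

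By Plancherel in time, the left side in Theorem 3 is the integral over $E\in\mathbb R$ of the left side of (20). Choose a finite union $I'$ of admissible intervals with $\int_{I'}\nu\ge1-\epsilon$. By (1), the energies outside $I'$ contribute at most
$$1-\frac1\pi\int_{I'}\mathbb E\operatorname{Im}G^\lambda_{00}\,dE\le\epsilon+o(1).$$
Integrate (20) over $I'$ and let $\epsilon\to0$. ∎
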